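\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{argument}[theorem]{Argument}

\newcommand{\R}{\mathbf R}
\newcommand{\LL}{\mathbf L}
\newcommand{\Mfld}{\mathsf{Mfld}}
\newcommand{\PSh}{\mathsf{PSh}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ExpP}{\operatorname{Exp}_{\mathrm P}}
\newcommand{\sm}{\smallsetminus}
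\newcommand{\rf}[1]{\textnormal{[\ref{#1}]}}

\title{Closed manifolds via profinite exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Factorisation homology and embedding calculus study a manifold \(M\)
through its exponential, the space of its finite subsets. We replace
finite subsets by compact totally disconnected ones. This attaches to
\(M\) a hypersheaf \(\widehat M\), which we prove to be a complete
invariant
\[
  \widehat M \simeq \widehat N \iff M \cong N
\]
of closed manifolds of dimension \(d \geq 5\), with arbitrary fundamental
group. It classifies topological manifolds up to homeomorphism and smooth
manifolds up to diffeomorphism. It also detects isomorphisms up to
pseudo-isotopy.

The proof rests on a rigidity theorem for stratifications with two strata.
Every such manifold contains a Cantor set with the following property: a
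stratified map to another closed \(d\)-manifold, which is an embedding near
the Cantor set and a homotopy equivalence between the open strata, is
homotopic to a homeomorphism.

As an application, \(M\) is determined by the homotopy type of the diagram
of embedding spaces \(\Emb(U,M)\), where \(U\) ranges over the open subsets
of \(\R^d\).
\end{abstract}

\tableofcontents
\bigskip

The finite subsets of a manifold \(M\) form a stratified space, its
exponential. Locally constant factorisation algebras on \(M\) are
constructible cosheaves on that space \cite[5.5.4]{HA}, and Lejay has shown
that its constructible hypersheaves are the representations of its exit
paths \(\infty\)-category \cite{Lejay,CL}. These theories thus see \(M\)
through a homotopical object, assembled from configuration spaces. Once
tangential data and the maps forgetting points are included, this object
becomes the \emph{Disc-presheaf} of \(M\): the restriction of
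\(\Emb(-,M)\) to finite disjoint unions of discs. It governs both
factorisation homology \cite{AF} and embedding calculus \cite{BW}.

One would like such an object to classify manifolds, but finite subsets
are known to lose information. Krannich and Kupers have shown that the
space of smooth manifolds realising the Disc-presheaf of a closed spin
manifold of dimension at least \(5\) is never contractible
\cite[Theorem C]{KK}. Some exotic spheres are detected, by work of Knudsen
and Kupers \cite{KnK}. Yet in dimensions \(4k-1\), those which bound
parallelisable manifolds are invisible in every finite truncation, by work
of Krannich, Kupers and Mezher \cite{KKM}. Gripaios and Randal-Williams
have found a similar limitation for topological field theories \cite{GRW}.

We shall show that a complete invariant can be obtained while keeping
supports of dimension zero.

\begin{definition*}[Profinite subset]
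A subset of a manifold is profinite if it is compact and totally
disconnected.
\end{definition*}

A presheaf on the \(\infty\)-category of \(d\)-manifolds and open
embeddings has a stalk at each profinite subset of each manifold. Inverting
the maps which are equivalences on these stalks turns \(\Emb(-,M)\) into a
hypersheaf \(\widehat M\). The same procedure with finite subsets gives the
Disc-presheaf.

\begin{theorem*}[{\rf{classification}} Classification]
Let \(M\) and \(N\) be closed smooth manifolds of dimension \(d\geq 5\).
The map \(M \to N\) underlying any equivalence
\[
  \widehat M \simeq \widehat N
\]
is homotopic to a diffeomorphism. Two diffeomorphisms inducing homotopic
maps \(\widehat M \to \widehat N\) are pseudo-isotopic. The same holds for
topological manifolds and homeomorphisms.
\end{theorem*}

One consequence can be stated without any sheaf theory.

\begin{theorem*}[{\rf{euclidean}} Euclidean open sets]
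A closed smooth, or topological, manifold \(M\) of dimension \(d \geq 5\)
is determined up to isomorphism by the presheaf of spaces \(\Emb(-,M)\) on
the \(\infty\)-category of open subsets of \(\R^d\).
\end{theorem*}

A profinite subset has neighbourhoods made of arbitrarily small disjoint
pieces. Such a neighbourhood is null-homotopic in each component of \(M\),
so it carries no characteristic class and no essential loop of \(M\). The
information comes from the complement, because a Cantor set can be wild.

\begin{theorem*}[{\rf{cantor}} Rigidity]
Every non-empty closed topological manifold \(M\) of dimension
\(d \geq 5\) contains a Cantor set \(C\) with the following property. Let
\(F \colon M \to N\) be a map to a closed \(d\)-manifold, which is an open
embedding near \(C\) and restricts to a homotopy equivalence
\[
  M \sm C \longrightarrow N \sm F(C).
\]
Then \(F\) is homotopic to a homeomorphism.
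\end{theorem*}

Three earlier results enter its proof. Leary's version \cite{Leary} of the
theorem of Kan and Thurston \cite{KT} gives a map from a non-positively
curved cube complex to \(M\), with acyclic homotopy fibres. The idea behind
Dranishnikov's Eilenberg--Borsuk theorem \cite{Dr,DD} gives a section of
this map away from a Cantor set. The Farrell--Jones conjecture, proved for
CAT(0) groups by Bartels and L\"uck \cite{BL}, then kills the surgery
obstructions which are supported away from that set. Leary, following
Block, had already applied his construction to assembly maps. In dimension
three, the Cantor set with hyperbolic complement of Souto and Stover
\cite{SS} is a related phenomenon.

Two difficulties separate rigidity from classification. An abstract
equivalence of hypersheaves has to be turned into an actual stratified
map, and rigidity produces only homeomorphisms. We shall overcome both by
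letting the profinite subset vary in families.

The first section introduces profinite hypersheaves and families of germs.
The second proves the rigidity theorem and the third the classification
theorem. The last one applies it to Euclidean open sets, homology theories,
exotic spheres and mapping class groups.

\section{Profinite hypersheaves}

Manifolds are Hausdorff and second countable. We fix a dimension \(d\) and
work in one of two settings, topological or smooth. An isomorphism is,
accordingly, a homeomorphism or a diffeomorphism. The empty set counts as
zero-dimensional.

\subsection{The profinite exponential}

Let \(P\) and \(N\) be \(d\)-manifolds without boundary. A \emph{family of
embeddings} parametrised by a space \(T\) is a continuous map
\(e \colon \mathcal U \to N\), defined on an open subset of \(T \times P\),
whose restriction \(e_t\) to each fibre is an open embedding. In the smooth
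setting, each \(e_t\) is a smooth embedding and all derivatives along \(P\)
are continuous on \(\mathcal U\).

The families defined on all of \(\Delta^k \times P\) are the
\(k\)-simplices of a Kan complex \(\Emb(P,N)\). These are the mapping
spaces of an essentially small \(\infty\)-category \(\Mfld\). We write
\(\Iso(P,N) \subset \Emb(P,N)\) for the space of isomorphisms.

\begin{definition}[Profinite exponential]
The profinite exponential \(\ExpP(P)\) is the set of profinite subsets of
\(P\), with the topology generated by the subsets \(\ExpP(U)\) for
\(U \subset P\) open. The stalk of a presheaf of spaces \(\mathcal X\) on
\(\Mfld\) at a point \(C \in \ExpP(P)\) is
\[
  \mathcal X_C = \varinjlim_{C \subset U \subset P} \mathcal X(U).
\]
\end{definition}

On finite subsets, this topology is the coarsest of the three studied by
Cepek and Lejay \cite{CL}.

\begin{definition}[Profinite hypersheaf]
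A map in \(\PSh(\Mfld)\) is a stalkwise equivalence if it induces an
equivalence at every profinite subset of every manifold. A profinite
hypersheaf is a presheaf which is local for these maps.
\end{definition}

Stalks preserve colimits. Hence profinite hypersheaves form a reflective
subcategory, and the reflector inverts exactly the stalkwise equivalences
\cite[5.5.4.15, 5.5.4.16]{HTT}. We shall denote by \(\widehat M\) the
reflection of \(\Emb(-,M)\), and by \(\Eq(\widehat M,\widehat N)\) the
space of equivalences.

\begin{remark}
The stalk at a finite subset is the value on a finite disjoint union of
discs. Using only those stalks, one would obtain the \(\infty\)-category of
Disc-presheaves.
\end{remark}

\subsection{Families of germs}

A \emph{parameter space} shall be a compact topological manifold \(B\),
possibly with boundary.

\begin{definition}[Germs along a family]
A family of profinite subsets of \(P\) is a compact subset
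\(Z \subset B \times P\) whose fibres \(Z_b\) are profinite; equivalently,
it is a continuous map \(B \to \ExpP(P)\).

We let \(E_Z(N)\) be the simplicial set whose \(k\)-simplices are the germs
along \(\Delta^k \times Z\) of families of embeddings into \(N\)
parametrised by \(\Delta^k \times B\).
\end{definition}

This is a simplicial functor of \(N\). It is contravariant for inclusions
of families and for change of parameter space. When \(B\) is a point,
\(E_C(N)\) is the stalk of \(\Emb(-,N)\) at \(C\).

\begin{lemma}[Isotopy extension]\label{isotopy}
Let \(e\) be a germ of family of embeddings along \([0,1] \times Z\). There
is a family \(\Theta\) of automorphisms of \(N\), parametrised by
\([0,1] \times B\), such that \(\Theta_{0,b} = \mathrm{id}\) and
\(\Theta_{t,b}\, e_{0,b} = e_{t,b}\) near \([0,1] \times Z\).

Consequently \(E_Z(N) \to E_{Z'}(N)\) is a Kan fibration for each closed
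\(Z' \subset Z\).
\end{lemma}

\begin{proof}
Each point of \(B\) has a neighbourhood \(A\), homeomorphic to a cube, such
that \(e\) is defined on some \([0,1] \times A \times U\), with \(U\)
containing a compact neighbourhood of all the \(Z_b\) for \(b \in A\). Over
\(A\), the claim is the usual parametrised isotopy extension theorem
\cite{EK}, \cite[6.5]{Sieb}, \cite{Palais}.

Let \(\Theta\) and \(\Theta'\) be solutions over open sets \(O\) and
\(O'\). Over the intersection, \(G = \Theta^{-1}\Theta'\) is the identity
for \(t=0\), and also near \(e_0(Z)\). Choose
\(\rho \colon O \cup O' \to [0,1]\) equal to \(0\) near \(O \sm O'\) and to
\(1\) near \(O' \sm O\). Then \(\Theta_{t,b}\,G_{\rho(b)t,b}\) extends to a
solution over \(O \cup O'\). Finitely many such steps give a solution over
\(B\).

A horn inclusion is homeomorphic to
\(\{0\} \times I^{k-1} \subset [0,1] \times I^{k-1}\). To lift a horn, apply
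the first claim to the family \(I^{k-1} \times Z'\), and compose \(\Theta\)
with the given germ along \(I^{k-1} \times Z\).
\end{proof}

We shall use twice the following form of Gromov's theory of flexible
sheaves \cite[2.2]{Gromov}.

\begin{argument}[Flexibility]\label{flexible}
Suppose given simplicial sets \(G(A)\), contravariant in the compact
subsets \(A\) of a parameter space \(B\), such that
\begin{itemize}
\item \(G(\emptyset)\) is a point and all restrictions are Kan fibrations;
\item \(G(A \cup A') = G(A) \times_{G(A \cap A')} G(A')\);
\item \(G(A)\) is the colimit of the values on compact neighbourhoods of
  \(A\).
\end{itemize}
These pullbacks and colimits are homotopy pullbacks and homotopy colimits.
So the \(G(A)\) are the spaces of sections over compact subsets of a sheaf
on \(B\) \cite[7.3.4.9]{HTT}. Sheaves on a manifold are hypercomplete
\cite[7.2.1.12, 7.2.3.6]{HTT}. Hence a map between two such systems which
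is an equivalence at each point is an equivalence for every \(A\).
\end{argument}

\begin{lemma}\label{germsheaf}
The spaces \(E_{Z|A}(N)\), for \(A \subset B\) compact, are the sections of
a sheaf \(\mathcal E_Z(N)\) on \(B\). Its stalk at \(b\) is equivalent to
\(E_{Z_b}(N)\), naturally in \(N\).
\end{lemma}

\begin{proof}
Here \(Z|A = Z \cap (A \times P)\), and germs are still taken in
\(B \times P\). The first condition above is \rf{isotopy}, and the third
follows from the compactness of \(Z\). For the second, two compatible germs
glue to a germ of map \(e\). The map
\((t,b,x) \mapsto (t,b,e_{t,b}(x))\) is locally injective, and injective on
the compact set \(\Delta^k \times Z|(A \cup A')\). It is thus injective
near that set.

The stalk at \(b\) is the filtered colimit, over contractible
neighbourhoods \(A\) of \(b\) and neighbourhoods \(U\) of \(Z_b\), of the
spaces of families \(A \times U \to N\). Each of these retracts by
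deformation onto the constant families \(\Emb(U,N)\).
\end{proof}

\subsection{Admissible functors}

\begin{definition}[Admissible functor]
Let \(B\) be a manifold, possibly with boundary and possibly non-compact. A
functor \(\mathcal A \colon \Mfld \to \Sh(B)\) is admissible if its colimit
preserving extension \(\overline{\mathcal A}\) to \(\PSh(\Mfld)\) inverts
stalkwise equivalences.
\end{definition}

\begin{argument}[Transport]\label{transport}
Equivalences of profinite hypersheaves shall be used only through the
following observations.
\begin{itemize}
\item If \(\mathcal A\) is admissible, then
  \(\mathcal A(M) \simeq \overline{\mathcal A}(\widehat M)\). We get a map
  \[
    \Eq(\widehat M,\widehat N) \longrightarrow
    \Eq(\mathcal A(M),\mathcal A(N)), \qquad \varphi \mapsto \varphi_*
  \]
  extending the action of \(\Iso(M,N)\).
\item The extension \(\overline{\mathcal A}\) is functorial in
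  \(\mathcal A\), and commutes with pullback along a map \(B' \to B\). So
  \(\varphi_*\) is coherently compatible with natural transformations
  between admissible functors and with change of base. It therefore acts
  on spaces of global sections and on their fibre products.
\item Admissibility can be checked on each stalk over \(B\), by
  hypercompleteness, and it is stable under colimits of functors. The
  space-valued functor \(E_C\) is admissible, its extension being the stalk
  at \(C\). Hence each \(\mathcal E_Z\) is admissible \rf{germsheaf}.
\end{itemize}
\end{argument}

\section{Rigidity}

In this section manifolds are topological, of any dimension, and may have a
boundary.

\subsection{Sections away from a zero-dimensional set}

The next lemma is a version for bundles of a case of Dranishnikov's theorem
\cite{Dr,DD}, the one where the join with \(S^0\) is contractible. We give
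a direct proof.

\begin{lemma}\label{section}
Let \(E \to X\) be a locally trivial bundle over a manifold, whose fibres
are acyclic CW-complexes. It has a section over the complement of a closed
zero-dimensional subset of \(X\).
\end{lemma}

\begin{proof}
A map from a closed subset of a compact metric space to a CW-complex lands
in a finite subcomplex, so it extends to a neighbourhood. It extends to the
whole space if the complex is contractible. Working in finitely many
charts, we see that a section of \(E\) over a compact set extends to a
compact neighbourhood of that set.

Choose a sequence of pairs \(K_i \subset V_i\), where \(K_i\) is compact
and \(V_i\) is open with compact closure in a trivialising chart. We
require that each neighbourhood of each point \(x\) contain some \(V_i\)
with \(x \in K_i\). We shall build compact sets \(A_i\) with compatible
sections \(s\), starting from \(A_0 = \emptyset\).

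Over \(\overline V_i\), view \(s\) as a map to the fibre \(\Phi\). The
unreduced suspension \(\Sigma\Phi\), a quotient of
\(\Phi \times [-1,1]\), is simply connected and acyclic, hence
contractible. Choose \(t \colon \overline V_i \to [-1,1]\) equal to \(1\)
on \(K_i\) and to \(-1\) on \(\overline V_i \sm V_i\). Consider the map to
\(\Sigma\Phi\) given by \([s,t]\) on \(A_i \cap \overline V_i\), by the
north pole on \(K_i\), and by the south pole on
\(\overline V_i \sm V_i\). Extend it to \(\overline V_i\), and let \(u_i\)
be the suspension coordinate of the extension.

On the compact set \(L_i = u_i^{-1}(0)\), the extension takes values in the
equator \(\Phi\) and agrees with \(s\) on \(A_i \cap L_i\). So \(s\)
extends to \(A_i \cup L_i\), and then to a compact neighbourhood
\(A_{i+1}\) of it.

The union of the \(A_i\) is open and carries a section. Let \(Z\) be its
complement. Since \(Z\) misses \(L_i\), the set \(Z \cap \{u_i > 0\}\) is
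compact and open in \(Z\). It contains \(Z \cap K_i\) and lies in \(V_i\).
Hence \(Z\) is zero-dimensional.
\end{proof}

\begin{definition}[Cubical map]
A map is cubical if its restriction to each compact subset factors, up to
homotopy, through a finite locally CAT(0) cube complex.
\end{definition}

\begin{theorem}[{\cite[Theorem A]{Leary}}]
For each simplicial complex \(Y\), there is a locally \textup{CAT(0)} cube
complex \(T_Y\) and a map \(T_Y \to Y\) which is a homology isomorphism for
all local coefficients on \(Y\). The complex \(T_Y\) is the union of the
finite complexes \(T_{Y'}\), for \(Y' \subset Y\) finite.
\end{theorem}

\begin{proposition}\label{cubical}
Every manifold \(X\) has a closed zero-dimensional subset \(Z\) such that
the inclusion \(X \sm Z \subset X\) is cubical.
\end{proposition}

\begin{proof}
Choose a simplicial complex \(Y\) homotopy equivalent to \(X\). The
condition on \(T_Y \to Y\) means that its homotopy fibres are acyclic
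\cite{HH}. Represent this map by a minimal Kan fibration. Its realisation
is a locally trivial bundle with CW fibres \cite{GZ}, which we pull back to
\(X\). A section over \(X \sm Z\) \rf{section} factors the inclusion, up to
homotopy, as \(X \sm Z \to T_Y \to X\). A compact subset is sent into some
finite \(T_{Y'}\).
\end{proof}

\begin{warning}
The set \(Z\) meets every essential map \(S^k \to X\) with \(k \geq 2\). In
general it is therefore wild, and cannot be avoided by general position.
\end{warning}

\subsection{Surgery}

Let \(\LL\) be the periodic quadratic L-theory spectrum of the integers,
and \(\LL\langle 1\rangle\) its cover with homotopy in degrees at least
\(1\). Homology and L-groups are twisted by the orientation character. The
groups \(\mathrm{Wh}(W)\) and \(L^s_*(W)\) are those of the fundamental
groups of the components of \(W\), summed together.

Let \(W\) be a compact manifold of dimension \(n \geq 5\). Consider the
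degree one normal maps to \(W \times I^j\) which are homeomorphisms on the
boundary. Their normal bordism classes are identified with
\(H_{n+j}(W;\LL\langle 1\rangle)\), and the surgery obstruction is the
assembly map
\[
  H_{n+j}(W;\LL\langle 1\rangle) \longrightarrow H_{n+j}(W;\LL)
  \longrightarrow L^s_{n+j}(W)
\]
\cite[18.3, 18.5, Appendix A]{Ranicki}. The identification is by Poincar\'e
duality. So extending a normal map by the identity, along an inclusion of
codimension zero, corresponds to the induced map in homology.

\begin{theorem}[{\cite[Theorem B and the proposition following it]{BL}}]
\label{FJ}
Let \(K\) be a finite locally \textup{CAT(0)} cube complex, with any
orientation character. Then \(\mathrm{Wh}(K) = 0\), and
\(H_j(K;\LL) \to L^s_j(K)\) is bijective for all \(j\).
\end{theorem}

Submanifolds of codimension zero shall have a bicollared frontier, and may
meet the boundary. By topological transversality
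\cite[Essay III]{KS}, \cite[9.5]{FQ}, every compact subset of a manifold
has a neighbourhood which is a compact submanifold of this kind.

\begin{lemma}\label{surgery}
Let \(W_0 \subset W_1 \subset W_2 \subset W_3\) be cubical inclusions of
compact submanifolds, all of dimension \(n \geq 5\). Let
\(g_0 \colon V_0 \to W_0\) be a homotopy equivalence of compact
\(n\)-manifolds restricting to a homeomorphism of boundaries, and let
\(g_i \colon V_i \to W_i\) be its extension by the identity. Then \(g_3\)
is homotopic to a homeomorphism, relative to the boundary.
\end{lemma}

\begin{proof}
Factor each inclusion as \(W_{i-1} \to K_i \to W_i\), and give \(K_i\) the
orientation character pulled back from \(W_i\). The spectrum
\(\LL/\LL\langle 1\rangle\) has no homotopy in positive degrees, and
\(W_i\) has no homology above degree \(n\). Therefore
\(H_{n+1}(W_i;\LL/\LL\langle 1\rangle) = 0\), and the map
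\begin{equation}\label{connective}
  H_j(W_i;\LL\langle 1\rangle) \longrightarrow H_j(W_i;\LL)
\end{equation}
is injective for \(j = n\) and surjective for \(j = n+1\).

The Whitehead torsion of \(g_1\) is the image of that of \(g_0\). It
vanishes because \(\mathrm{Wh}(K_1) = 0\). So \(g_1\), \(g_2\) and \(g_3\)
are simple.

The normal invariant of \(g_1\) then assembles to zero in \(L^s_n(W_1)\).
Its image in \(H_n(K_2;\LL)\) vanishes \rf{FJ}, and so does its image in
\(H_n(W_2;\LL)\). By injectivity of \eqref{connective}, the normal
invariant of \(g_2\) is zero.

Choose a normal bordism, relative to the boundary, from \(g_2\) to the
identity. It has a surgery obstruction in \(L^s_{n+1}(W_2)\). Its extension
to \(W_3\) has an obstruction \(\sigma\) which comes from
\(L^s_{n+1}(K_3)\), hence from \(H_{n+1}(W_3;\LL)\) \rf{FJ}. By
surjectivity of \eqref{connective}, some normal map to \(W_3 \times I\),
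which is a homeomorphism on the boundary, has obstruction \(-\sigma\).
Stacking the two gives a normal bordism from \(g_3\) to a homeomorphism,
with zero obstruction. Surgery turns it into an s-cobordism of dimension
\(n+1 \geq 6\) relative to the boundary, which is a product
\cite{Wall,KS}.
\end{proof}

\subsection{Stratified equivalences}

\begin{definition}[\(Z\)-equivalence]
Let \(P\) and \(Q\) be compact \(n\)-manifolds and let \(Z \subset P\) be
closed. A \emph{\(Z\)-map} is a map \(F \colon P \to Q\) which is an open
embedding on a neighbourhood of \(Z\) and sends \(P \sm Z\) into
\(Q \sm F(Z)\). It is a \emph{\(Z\)-equivalence} if
\(P \sm Z \to Q \sm F(Z)\) is a homotopy equivalence. A
\emph{\(Z\)-homotopy} is a homotopy through \(Z\)-maps which is constant on
a neighbourhood of \(Z\).
\end{definition}

\begin{lemma}\label{shrink}
A \(Z\)-equivalence is a \(Z'\)-equivalence for each closed
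\(Z' \subset Z\).
\end{lemma}

\begin{proof}
It is a \(Z'\)-map because it is injective on \(Z\). Let \(U \supset Z\) be
an open set on which \(F\) is an open embedding. The space \(P \sm Z'\) is
the union of the open sets \(P \sm Z\) and \(U \sm Z'\), which meet in
\(U \sm Z\). Likewise \(Q \sm F(Z')\) is the union of \(Q \sm F(Z)\) and
\(F(U \sm Z')\), which meet in \(F(U \sm Z)\). The map \(F\) is an
equivalence on each of the three pieces.
\end{proof}

\begin{theorem}[Rigidity]\label{rigidity}
Let \(P\) be a compact manifold of dimension \(n \geq 5\) and let
\(Z \subset P\) be closed. There is a closed subset
\(Z^\sharp \supset Z\), with \(Z^\sharp \sm Z\) zero-dimensional, having
the following property. Every \(Z^\sharp\)-equivalence
\(F \colon P \to Q\) which restricts to a homeomorphism of boundaries is
\(Z\)-homotopic to a homeomorphism, relative to \(\partial P\).
\end{theorem}

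\begin{proof}
Put \(X_3 = P \sm Z\). Three applications of \rf{cubical} give cubical
inclusions of open sets \(X_0 \subset X_1 \subset X_2 \subset X_3\), with
zero-dimensional differences. Let \(Z^\sharp = P \sm X_0\). Then
\(Z^\sharp \sm Z\) is a countable union of compact zero-dimensional sets,
so it is zero-dimensional.

Let \(F\) be as in the statement and put \(Y_0 = Q \sm F(Z^\sharp)\).
Choose a compact submanifold \(W \subset X_0\) of codimension zero, so
large that \(F\) is an open embedding near the closure of \(P \sm W\). For
each compact submanifold \(W' \supset W\) of \(P\), of codimension zero,
\[
  V(W') = Q \sm F(P \sm W')
\]
is a compact submanifold of \(Q\). These exhaust \(Y_0\) when \(W'\)
exhausts \(X_0\).

Let \(A \subset X_0\) and \(A' \subset Y_0\) be the complements of
\(W \sm \partial W\) and of \(V(W) \sm \partial V(W)\). Both inclusions are
cofibrations, and \(F\) maps \(A\) homeomorphically onto \(A'\). Therefore
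\(F \colon X_0 \to Y_0\) is a homotopy equivalence under \(A\). It has an
inverse \(G\) extending \((F|A)^{-1}\), with homotopies
\(GF \simeq \mathrm{id}\) and \(FG \simeq \mathrm{id}\) constant on \(A\)
and on \(A'\).

The images of \(W\) and \(V(W)\) under these maps and homotopies are
compact. Choose a compact submanifold \(W_0\) of \(X_0\), containing \(W\),
such that \(W_0\) and \(V(W_0)\) contain them. Then \(F\) and \(G\)
restrict to homotopy equivalences between \(W_0\) and \(V(W_0)\), inverse
to each other relative to the boundary.

Choose successively compact submanifolds \(W_i \subset X_i\), for
\(i = 1,2,3\), so large that \(W_{i-1} \subset W_i\) is cubical. This is
possible because a finite complex and a homotopy of \(W_{i-1}\) have
compact images in \(X_i\). Apply \rf{surgery} to
\(G \colon V(W_0) \to W_0\), using \(F\) to identify \(W_3 \sm W_0\) with
\(V(W_3) \sm V(W_0)\). The resulting map \(V(W_3) \to W_3\) is homotopic to
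a homeomorphism relative to the boundary. So is its homotopy inverse
\(F \colon W_3 \to V(W_3)\).

Extend this last homotopy by the constant one outside \(W_3\). It ends at a
homeomorphism \(P \to Q\). It is a \(Z\)-homotopy because \(W_3\) misses
\(Z\) and \(V(W_3)\) misses \(F(Z)\).
\end{proof}

\begin{corollary}\label{cantor}
Every non-empty closed manifold of dimension at least \(5\) contains a
Cantor set \(C\) such that each \(C\)-equivalence to a closed manifold is
homotopic to a homeomorphism.
\end{corollary}

\begin{proof}
Take \(Z = \emptyset\), so that \(Z^\sharp\) is profinite. We may enlarge
\(Z^\sharp\) \rf{shrink}. Make it non-empty, then add Cantor sets through
its isolated points, with diameters tending to zero. The result is a Cantor
set.
\end{proof}

\section{Classification via hypersheaves}

We now fix two closed \(d\)-manifolds \(M\) and \(N\), in either setting.

\subsection{Stratified representatives}

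To extract a globally defined map from germs, we add to the profinite
subset one point that moves freely in \(M\).

Let \(Z \subset B \times M\) be a family of profinite subsets. Over the
parameter space \(B \times M\), consider the two families
\[
  Z^- = \{(b,y,x) : x \in Z_b\}
  \quad \subset \quad
  Z^+ = \{(b,y,x) : x \in Z_b \cup \{y\}\}
\]
and put
\[
  S_Z(N) = E_{Z^+}(N) \times_{E_{Z^-}(N)} E_Z(N).
\]
This is a Kan complex and a homotopy fibre product \rf{isotopy}. Each of
its vertices \((e^+,e)\) defines a map
\[
  F \colon B \times M \longrightarrow B \times N, \qquad
  F(b,y) = \bigl(b,\, e^+_{b,y}(y)\bigr).
\]
When \((b,y)\) is near \(Z\), the point \((b,y,y)\) is near \(Z^-\), and so
\(F(b,y) = (b,e_b(y))\). Thus \(F\) is an open embedding near \(Z\). When
\(y \notin Z_b\), the injectivity of \(e^+_{b,y}\) gives
\(F_b(y) \notin e_b(Z_b)\). Hence \(F\) is a \(Z\)-map.

The germs of the identity form a vertex \(u \in S_Z(M)\). Transport
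\rf{transport} gives a map
\begin{equation}\label{orbit}
  \Eq(\widehat M,\widehat N) \longrightarrow S_Z(N), \qquad
  \varphi \mapsto \varphi_* u.
\end{equation}
Up to homotopy, it is compatible with shrinking \(Z\) and with changing
\(B\), and it restricts on \(\Iso(M,N)\) to \(h \mapsto (h,h)\).

\begin{definition}[Underlying map]
The map underlying \(\varphi\) is the homotopy class \(M \to N\) obtained
from \(\varphi_* u\) when \(B\) is a point and \(Z\) is empty.
\end{definition}

\begin{lemma}\label{fibres}
Let \(F\) be defined by a vertex in the component of \(\varphi_* u\). Then
each \(F_b \colon M \to N\) is a \(Z_b\)-equivalence, homotopic to the map
underlying \(\varphi\).
\end{lemma}

\begin{proof}
By change of base, we may assume that \(B\) is a point; we write \(C\) for
\(Z\). Shrinking \(C\) to the empty set does not change \(F\), which gives
the second claim.

Let \(D(N)\) be the simplicial set whose \(k\)-simplices are the pairs of a
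\(k\)-simplex \(e\) of \(E_C(N)\) and a map \(y \colon \Delta^k \to N\)
with \(y(t) \notin e_t(C)\) for all \(t\). The projection
\(D(N) \to E_C(N)\) is a Kan fibration \rf{isotopy}, with fibre
\(\Sing(N \sm e(C))\) over \(e\).

The functor \(D\) is admissible. Indeed, consider the profinite subset
\(C \amalg \{0\}\) of \(M \amalg \R^d\). The simplicial group of germs at
\(0\) of embeddings of \(\R^d\) fixing \(0\) acts freely on
\(E_{C \amalg \{0\}}(N)\). The quotient is \(D(N)\), because the tangent
(micro)bundle of \(N\) becomes trivial over a simplex. So \(D\) is the
homotopy quotient of an admissible functor by a group action.

Let \(V = M \sm C\). The families of points of \(D(N)\) parametrised by
open subsets of \(V\) define a sheaf on \(V\). It is the constant sheaf
with value \(D(N)\), since the inclusion of constant families is an
equivalence on stalks, as in \rf{germsheaf}. Its global sections are
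\(\Map(V,D(N))\). In the same way, \(\mathcal E_{C^-}(N)\) is constant with
value \(E_C(N)\). Sending \(e^+_y\) to its germ along \(C\) and its value
at \(y\) defines a map from \(\mathcal E_{C^+}(N)|V\) to the constant sheaf
\(D(N)\). This is a natural transformation of admissible functors, over the
constant sheaf \(E_C(N)\). The induced map
\[
  S_C(N) \longrightarrow
  \Map(V,D(N)) \times_{\Map(V,E_C(N))} E_C(N)
\]
therefore commutes with \(\varphi_*\) \rf{transport}.

A point of the target consists of a germ \(e\) and a map from \(V\) to the
fibre \(N \sm e(C)\). On the target, \(\varphi_*\) is composition with an
equivalence between the fibrations \(D(M) \to E_C(M)\) and
\(D(N) \to E_C(N)\). So it preserves the components on which the map from
\(V\) to the fibre is an equivalence. The image of \(u\) lies in such a
component, its map being the identity of \(V\). Hence so does the image
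\((e,F|V)\) of our vertex.
\end{proof}

The complement of \(Z\) need not be a fibration over \(B\). It is open in a
product, which is enough.

\begin{lemma}\label{total}
Let \(X \subset B \times M\) and \(Y \subset B \times N\) be open. A map
\(F \colon X \to Y\) over \(B\), which is a homotopy equivalence on each
fibre, is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let \(\alpha \colon S^{k-1} \to X\) and \(\alpha' \colon D^k \to Y\) be
maps with \(\alpha' = F\alpha\) on the sphere. After a radial homotopy,
\(\alpha\) is defined and this equality holds near \(S^{k-1}\). Let
\(\beta \colon D^k \to B\) be the projection of \(\alpha'\).

For \(A \subset D^k\) compact, let \(G_X(A)\) be the simplicial set of
germs along \(\Delta^\bullet \times A\) of maps to \(X\) lifting \(\beta\).
It satisfies the conditions of \rf{flexible}: a homotopy given near \(A\)
is extended by multiplying its time parameter by a cut-off function. As
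\(X\) is open in a product, the stalk at \(t\) is equivalent to the fibre
\(X_{\beta(t)}\). The same holds for \(Y\).

So \(G_X \to G_Y\) is an equivalence over \(D^k\) and over \(S^{k-1}\), and
then on the fibres of the restriction maps. This means that \(\alpha'\) is
homotopic, relative to \(S^{k-1}\), to the image of an extension of
\(\alpha\). Thus \(F\) is a weak equivalence between manifolds.
\end{proof}

\begin{definition}[Filling]
Let \(r \geq 0\), and let \(h = (h_t)\) be a family of isomorphisms
\(M \to N\) parametrised by \(S^{r-1}\). In the smooth setting we require
it to be smooth in \(t\). A filling of \(h\) is an extension to \(D^r\) of
the induced map \(S^{r-1} \to \Eq(\widehat M,\widehat N)\).
\end{definition}

For \(r = 0\), a filling is just an equivalence
\(\widehat M \simeq \widehat N\).

\begin{proposition}\label{representative}
Suppose given a filling of \(h\), and a family \(Z\) of profinite subsets
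of \(M\) parametrised by \(B = D^r \times \Delta^n\). There is a map
\(F \colon B \times M \to B \times N\) over \(B\) such that
\begin{itemize}
\item \(F\) is given by \(h\) over \(S^{r-1} \times \Delta^n\);
\item \(F\) is given by a family of embeddings near \(Z\);
\item over \(D^r \times \sigma\), for each face \(\sigma\) of \(\Delta^n\),
  the map \(F\) is a \(Z|(D^r \times \sigma)\)-equivalence.
\end{itemize}
If \(r = 0\), each \(F_b\) is homotopic to the map underlying the filling.
\end{proposition}

\begin{proof}
Triangulate \(D^r\) and compose the filling with \eqref{orbit}. As
\(S_Z(N)\) is a Kan complex, we get a simplicial map
\(\gamma \colon D^r \to S_Z(N)\) which is exactly \((h,h)\) on the
boundary. It is a continuous family of pairs of germs, so it defines maps
\(F^{\gamma(t)}\) depending continuously on \(t \in D^r\). Put
\[
  F(t,s,y) = F^{\gamma(t)}(t,s,y).
\]
The first two properties hold by construction. Each \(F_b\) is a
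\(Z_b\)-equivalence in the required homotopy class \rf{fibres}. The third
property follows from \rf{total}.
\end{proof}

\subsection{Topological case}

\begin{theorem}[Straightening, topological case]\label{top}
Let \(M\) and \(N\) be closed topological manifolds of dimension
\(d \geq 5\). Given a filling of \(h\), the homeomorphism
\(S^{r-1} \times M \to S^{r-1} \times N\) defined by \(h\) extends to a
homeomorphism
\[
  D^r \times M \longrightarrow D^r \times N.
\]
For \(r = 0\), it can be chosen homotopic to the map underlying the
filling.
\end{theorem}

\begin{proof}
Apply \rf{rigidity} to the empty subset of \(D^r \times M\). The resulting
set \(Z = \emptyset^\sharp\) is profinite, so it is a family of profinite
subsets over \(D^r\). With \(n = 0\), \rf{representative} provides a
\(Z\)-equivalence extending \(h\). It is homotopic to a homeomorphism
relative to the boundary.
\end{proof}

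\subsection{Smooth case}

Let \(g \colon X \to Y\) be an open topological embedding of smooth
manifolds, which is a smooth embedding near a closed subset \(X_\infty\).
It puts a second linear structure on the stable tangent microbundle of
\(X\). The difference between the two structures is a class
\[
  \delta(g) \in [(X,X_\infty),(\mathrm{Top}/\mathrm O,\ast)].
\]
This class is invariant under isotopies which are constant near
\(X_\infty\). It is compatible with restriction to open subsets and to the
boundary. Suppose that \(g\) is a homeomorphism between manifolds without
boundary, of dimension at least \(5\), and that \(\delta(g) = 0\). Then
\(g\) is isotopic to a diffeomorphism, relative to a neighbourhood of
\(X_\infty\) \cite[Essay I, 4.1 and Essay IV, 10.1]{KS}.

To make \(\delta\) vanish, we shall keep our homeomorphism smooth along the
fibres near a whole copy of \(M\). This copy is spread over the parameter
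space so as to meet each fibre in at most one point.

\begin{theorem}[Straightening, smooth case]\label{smooth}
Let \(M\) and \(N\) be closed smooth manifolds of dimension \(d \geq 5\).
Given a filling of \(h\), the diffeomorphism
\(S^{r-1} \times M \to S^{r-1} \times N\) defined by \(h\) extends to a
diffeomorphism
\[
  D^r \times M \longrightarrow D^r \times N.
\]
For \(r = 0\), it can be chosen homotopic to the map underlying the
filling.
\end{theorem}

\begin{proof}
Choose a smooth embedding \(\iota\) of \(M\) in the interior of a simplex
\(\Delta^n\). For each face \(\sigma\), put
\[
  P_\sigma = D^r \times \sigma \times M, \qquad
  Q_\sigma = D^r \times \sigma \times N,
\]
and write \(P\) and \(Q\) when \(\sigma = \Delta^n\). Let
\(\Gamma \subset P\) be the set of points \((t,\iota(x),x)\).

\emph{Choice of the family.}
Put \(Z_{n+1} = \Gamma\). For \(k = n,\dots,0\), let
\[
  Z_k = Z_{k+1} \cup \bigcup_{\dim \sigma = k}
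  (Z_{k+1} \cap P_\sigma)^\sharp,
\]
where \(\sharp\) is taken in \(P_\sigma\) \rf{rigidity}. The set \(Z_0\) is
compact, and each of its fibres over \(D^r \times \Delta^n\) is a countable
union of profinite sets. So \(Z_0\) is a family of profinite subsets. Let
\(F\) be given by \rf{representative} for this family.

\emph{Deformation to a homeomorphism.}
We construct maps \(F_k \colon P \to Q\), homotopic to \(F\) through maps
sending each \(P_\sigma\) to \(Q_\sigma\), such that
\begin{itemize}
\item \(F_k = F\) over \(S^{r-1}\) and near \(Z_k\);
\item \(F_k \colon P_\sigma \to Q_\sigma\) is a
  \((Z_k \cap P_\sigma)\)-equivalence for every \(\sigma\);
\item \(F_k \colon P_\sigma \to Q_\sigma\) is a homeomorphism when
  \(\dim\sigma < k\).
\end{itemize}
Start with \(F_0 = F\). Given \(F_k\), let \(\sigma\) have dimension \(k\).
On \(P_\sigma\), the map \(F_k\) is a homeomorphism of boundaries and a
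\((Z_{k+1} \cap P_\sigma)^\sharp\)-equivalence \rf{shrink}. So it is
\((Z_{k+1} \cap P_\sigma)\)-homotopic to a homeomorphism, relative to the
boundary \rf{rigidity}.

Extend these homotopies over the larger faces \(\tau\), by increasing
dimension. To do so, use Borsuk's homotopy extension theorem for maps
\(P_\tau \sm Z_{k+1} \to Q_\tau \sm F(Z_{k+1})\), keeping the homotopy
constant over \(S^{r-1}\) and on a small closed neighbourhood of
\(Z_{k+1}\). On every face, this is a \((Z_{k+1} \cap P_\tau)\)-homotopy
starting at a \((Z_{k+1} \cap P_\tau)\)-equivalence. Its end is the
required \(F_{k+1}\).

The map \(H = F_{n+1}\) is a homeomorphism over each face, and agrees with
\(F\) near \(\Gamma\). Extend it over \(\R^r\) by using \(h_{t/|t|}\) for
\(|t| \geq 1\), and extend \(\Gamma\) to
\(\Gamma' = \{(t,\iota(x),x) : t \in \R^r,\ x \in M\}\). All classes
\(\delta\) below are relative to the region \(|t| \geq 2\).

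\emph{Vanishing of the obstruction.}
Let \(H_\sigma\) be the restriction of \(H\) to
\(\R^r \times \sigma^\circ \times M\), where \(\sigma^\circ\) is the open
face. Near \(\Gamma'\), the map \(H\) is given by a family of smooth
embeddings, whose derivatives along \(M\) are continuous in all variables.
It is smooth in all variables for \(|t| > 1\). Approximate it, in the
\(C^1\) topology along the fibres, by a smooth family which agrees with it
for \(|t| \geq 3/2\), and interpolate along geodesics of \(N\).

For a close enough approximation, the interpolating maps are local
diffeomorphisms on the fibres. As \(\Gamma'\) meets each fibre at most
once, they form an isotopy of open embeddings on a small tubular
neighbourhood of \(\Gamma'\). So \(\delta(H_{\Delta^n})\) vanishes on this
neighbourhood. Its inclusion in
\(\R^r \times (\Delta^n)^\circ \times M\) is a homotopy equivalence of
pairs, and therefore \(\delta(H_{\Delta^n}) = 0\).

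Let \(\sigma\) be a face of codimension one in \(\tau\). The map \(H\)
restricts to a homeomorphism on the smooth manifold with boundary
\(\R^r \times (\tau^\circ \cup \sigma^\circ) \times M\). The inclusions of
its interior and of its boundary are homotopy equivalences of pairs. So
\(\delta(H_\tau) = 0\) implies \(\delta(H_\sigma) = 0\). Descending to a
vertex \(v\), we find \(\delta(H_v) = 0\).

The homeomorphism \(H_v \colon \R^r \times M \to \R^r \times N\) is thus
isotopic to a diffeomorphism, relative to a neighbourhood of
\(|t| \geq 2\). Restrict this diffeomorphism to the disc of radius \(2\)
and rescale. When \(r = 0\), it is homotopic to the restriction of \(F\)
over \(v\), hence to the underlying map.
\end{proof}

\begin{corollary}[Classification theorem]\label{classification}
Let \(M\) and \(N\) be closed manifolds of dimension \(d \geq 5\), in the
topological or in the smooth setting. The map underlying any equivalence
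\(\widehat M \simeq \widehat N\) is homotopic to an isomorphism. Two
isomorphisms which induce homotopic maps \(\widehat M \to \widehat N\) are
pseudo-isotopic.
\end{corollary}

\begin{proof}
These are the cases \(r = 0\) and \(r = 1\) of \rf{top} and \rf{smooth}.
\end{proof}

\begin{remark}
The isomorphism \(D^r \times M \to D^r \times N\) that we construct need
not commute with the projections to \(D^r\). For this reason, the argument
does not show that \(\Iso(M,N) \to \Eq(\widehat M,\widehat N)\) is an
equivalence of spaces. We leave that question open.
\end{remark}

\section{Examples of application}

Throughout this section \(d \geq 5\).

\subsection{Euclidean open sets}

Let \(\mathsf{Eucl} \subset \Mfld\) be the full subcategory of open subsets
of \(\R^d\). The Disc-presheaf uses only those which are finite disjoint
unions of balls.

\begin{theorem}\label{euclidean}
Two closed \(d\)-manifolds \(M\) and \(N\) are isomorphic if and only if
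the presheaves \(\Emb(-,M)\) and \(\Emb(-,N)\) on \(\mathsf{Eucl}\) are
equivalent.
\end{theorem}

\begin{proof}
A profinite subset splits into finitely many disjoint compact pieces, each
inside a chart. It thus has a neighbourhood isomorphic to an open subset of
\(\R^d\), and stalks depend only on the restriction \(i^*\) to
\(\mathsf{Eucl}\). The inclusion \(i\) is fully faithful, so the counit
\(i_! i^* \mathcal X \to \mathcal X\) is an equivalence on
\(\mathsf{Eucl}\), hence a stalkwise equivalence. An equivalence between
the restricted presheaves therefore gives
\(\widehat M \simeq \widehat N\), and \rf{classification} applies.
\end{proof}

\subsection{Homology theories}

Factorisation homology is characterised by codescent for the covers which
contain every finite subset \cite{AF}. Here is the profinite counterpart.

\begin{definition}[Profinite homology theory]
A profinite Weiss cover of \(M\) is a collection \(\mathcal R\) of open
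subsets, stable under passing to smaller open subsets, such that each
profinite subset of \(M\) lies in one of them.

A profinite homology theory is a symmetric monoidal functor \(\mathcal H\)
from \((\Mfld,\amalg)\) to a presentably symmetric monoidal
\(\infty\)-category, such that
\[
  \varinjlim_{U \in \mathcal R} \mathcal H(U) \longrightarrow
  \mathcal H(M)
\]
is an equivalence for each profinite Weiss cover.
\end{definition}

\begin{lemma}\label{cover}
For each profinite Weiss cover \(\mathcal R\) of \(M\), the map
\[
  \varinjlim_{U \in \mathcal R} \Emb(-,U) \longrightarrow \Emb(-,M)
\]
is a stalkwise equivalence.
\end{lemma}

\begin{proof}
At \(C\), the source is the homotopy colimit of the simplicial subsets
\(E_C(U)\) of \(E_C(M)\). Since
\(E_C(U) \cap E_C(U') = E_C(U \cap U')\), it is equivalent to their union.

Let \(e\) be a family of germs parametrised by a finite simplicial complex.
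Each \(e_t(C)\) is profinite, so it lies in some \(U \in \mathcal R\), and
the same \(U\) works for nearby parameters. After a fine enough
subdivision, every simplex thus lies in the union. The homotopy given by
subdividing keeps in the union those simplices which were already there.
Hence the union is weakly equivalent to \(E_C(M)\).
\end{proof}

\begin{theorem}
There is a profinite homology theory \(\mathcal H\) such that two closed
\(d\)-manifolds \(M\) and \(N\) are isomorphic if and only if
\(\mathcal H(M) \simeq \mathcal H(N)\).
\end{theorem}

\begin{proof}
Localise \(\PSh(\Mfld)\) at the maps of \rf{cover}. For every manifold
\(P\), the sets \(U \amalg P\) with \(U \in \mathcal R\) are cofinal in the
profinite Weiss cover of \(M \amalg P\) that they generate. So the
localisation is compatible with Day convolution \cite[2.2.1.9]{HA}, and its
composite \(\mathcal H\) with the Yoneda embedding is a profinite homology
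theory. The functor \(M \mapsto \widehat M\) factors through
\(\mathcal H\) \rf{cover}, and we conclude by \rf{classification}.
\end{proof}

\subsection{Exotic spheres and mapping classes}

In the smooth setting, the hypersheaf of an exotic sphere is never
equivalent to that of the standard sphere \rf{classification}. This applies
in particular to the Milnor spheres, which escape the invariants considered
in \cite{KKM,GRW}.

The second half of the classification theorem has the following
consequence.

\begin{theorem}
Let \(M\) be a simply connected closed smooth \(d\)-manifold. The
homomorphism
\[
  \pi_0 \operatorname{Diff}(M) \longrightarrow
  \pi_0 \Eq(\widehat M,\widehat M)
\]
is injective.
\end{theorem}

\begin{proof}
An element of the kernel is pseudo-isotopic to the identity
\rf{classification}. On a simply connected manifold of dimension at least
\(5\), pseudo-isotopy implies isotopy \cite{Cerf}.
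\end{proof}

\end{document}
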